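\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{exa}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thmM}{Main Theorem}
\newtheorem*{thmS}{Smoothing Theorem}

\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\Amp}{\operatorname{Amp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}

\begin{document}

\title{K\"ahler-Ricci flow: smoothing in big cohomology classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the solution of a complex Monge-Amp\`ere equation in a big cohomology class, with smooth positive density, is smooth on the ample locus. This was conjectured by Boucksom, Eyssidieux, Guedj and Zeriahi, who treated nef classes. We deduce it from a smoothing property of the twisted K\"ahler-Ricci flow in big classes, valid on any compact complex manifold. The same property continues the K\"ahler-Ricci and Chern-Ricci flows past their singular times, smoothly on the ample locus, for as long as the class is big.
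\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

By Yau's theorem \cite{Yau78}, each K\"ahler class of a compact K\"ahler manifold $(X,\omega)$ of dimension $n$ contains a K\"ahler form with prescribed volume form. Birational geometry leads to the same problem in classes that are only big. Let $\theta$ be a smooth closed real $(1,1)$-form with big cohomology class, let $dV$ be a smooth volume form and let $\la\in\R$. We look for $\theta$-plurisubharmonic functions $u$ such that
\begin{equation}\label{eq:MA}\tag{MA}
\langle(\theta+dd^cu)^n\rangle=e^{\la u}dV,
\qquad \int_Xe^{\la u}dV=\vol(\theta).
\end{equation}
The brackets denote the non-pluripolar product, and $dd^c=i\partial\overline\partial$.

Boucksom, Eyssidieux, Guedj and Zeriahi \cite{BEGZ10} solved \eqref{eq:MA} for $\la\ge0$; for $\la<0$ see \cite{DZ24}. Extending \cite{Tsu88,EGZ09}, they proved that the solution is smooth on the ample locus $\Amp(\theta)$ when the class is also \emph{nef} \cite[Theorem C]{BEGZ10}, and they expected this assumption to be superfluous (see also \cite{DGZ16}). One can reduce to the nef case if the class has a Zariski decomposition on a birational model. This applies to the canonical class by \cite{BCHM10}, but such decompositions do not exist in general \cite{Nak04}. To our knowledge, the best general result so far was the H\"older continuity of $u$ on $\Amp(\theta)$ \cite{DDGHKZ14}, while Laplacian bounds were available for envelopes \cite{DNT24}. Our purpose is to remove the nefness assumption.

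\begin{thmM}
Let $(X,\omega)$ be a compact K\"ahler manifold, and let $\theta$ be a smooth closed real $(1,1)$-form whose class is big. Fix $\la\in\R$ and let $u\in\PSH(X,\theta)$ be a solution of \eqref{eq:MA}. Then
\begin{itemize}
\item $u$ is smooth on $\Amp(\theta)$, and $\theta+dd^cu$ is a K\"ahler form there;
\item if $\theta+dd^c\rho$ is a K\"ahler current with analytic singularities and $\rho\le-1$, there is $C>0$ such that $e^{C\rho}\omega\le\theta+dd^cu\le e^{-C\rho}\omega$ on $\{\rho>-\infty\}$.
\end{itemize}
\end{thmM}

As in \cite{SzTo11}, we show that $u$ is left unchanged, up to scaling, by a flow which smoothes instantly. Set $\theta_t=\theta+t\chi$, where $\chi$ is a smooth closed real $(1,1)$-form, and consider
\begin{equation}\label{eq:flow}\tag{KR}
(\theta_t+dd^c\f_t)^n=e^{\dot\f_t}dV,
\end{equation}
with initial datum $\f_0\in\PSH(X,\theta)$. The forms $\omega_t=\theta_t+dd^c\f_t$ then follow the twisted K\"ahler-Ricci flow $\partial_t\omega_t=-\Ric(\omega_t)+\Ric(dV)+\chi$. In Definition \ref{def:barrier} we attach to these data a time $T\in[0,+\infty]$ and non-empty Zariski open sets $\Omega_t\subset X$, $0<t<T$.

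\begin{thmS}
Let $X$ be a compact complex manifold and let $\theta$ be a big form, not necessarily closed. For every $\f_0\in\PSH(X,\theta)$, the flow \eqref{eq:flow} has a largest subsolution $\f$ on $[0,T)$. It is a smooth solution, with $\omega_t>0$, on the open set $\{(t,x):x\in\Omega_t\}$, and $\f_t\to\f_0$ in $L^1$ as $t\to0$. Moreover:
\begin{itemize}
\item if $\chi=0$, then $T=+\infty$ and $\Omega_t$ contains all points of $\Amp(\theta)$ at which $\f_0$ has zero Lelong number;
\item if $\theta>0$ and $\f_0$ is bounded, then $T=\sup\{t:\theta_t\text{ is big}\}$ and $\Omega_t=\Amp(\theta_t)$.
\end{itemize}
\end{thmS}

For positive or semipositive reference forms, smoothing results of this kind are proved in \cite{ST17,GZ17,DNL17,To18,Dan26}. Song and Tian \cite{ST17} continue the flow through its singularities on projective varieties with rational initial class, using the minimal model program. In big transcendental classes, weak solutions were constructed by T\^o \cite{To21} and Dang \cite{Dan22}.

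\smallskip

Our starting point is the work of Di Nezza, Guedj and Lu on the formation of cusps \cite{DGL26a}. They select the flow by its maximality among subsolutions, and they show that $t\mapsto\f_t-n(t\log t-t)$ is concave. As a result, zero order bounds at neighbouring times control the volume form. Neither property needs the reference form to be closed, and we use this freedom to approximate a big class that is not nef.

Such a class is not a limit of K\"ahler classes. However, it becomes positive modulo $dd^c$ once we add a large multiple of $\omega$ \emph{only on a thin tube} around the poles of $\rho$. The resulting form is not closed, and its derivatives blow up as the tube shrinks. They blow up no faster than a power of $e^{-\rho}$, and this is exactly what Tsuji's weight \cite{Tsu88} can absorb in the second order estimate. To handle the torsion terms we use a device of Phong and Sturm \cite{PS10}, as is done for Hermitian and semipositive forms in \cite{TW15,GL23}.

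\smallskip

In {\it Section \ref{sec:max}} we construct the approximating flows and show that they decrease to the largest subsolution (Proposition \ref{pro:max}). {\it Section \ref{sec:unif}} contains their quasi-concavity in time (Proposition \ref{pro:concave}) and their zero order estimate (Proposition \ref{pro:c0}). The second order estimate (Theorem \ref{thm:c2}) and the Smoothing Theorem are proved in {\it Section \ref{sec:high}}. In {\it Section \ref{sec:ell}} we deduce the Main Theorem, extend it to singular densities (Theorem \ref{thm:sing}), and prove the smooth convergence of the flow on manifolds of general type (Theorem \ref{thm:KRF}).

\section{The maximal flow} \label{sec:max}

Until the end of Section \ref{sec:high}, $X$ is a compact connected complex manifold of dimension $n$ and $\omega$ is a Hermitian metric. Forms are smooth and real unless otherwise stated. For a closed set $Z\subset X$ we let $d_Z$ be the minimum of $1$ and the distance to $Z$.

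\subsection{Quasi-plurisubharmonic functions}

Given a $(1,1)$-form $\vartheta$, we denote by $\PSH(X,\vartheta)$ the set of quasi-plurisubharmonic (quasi-psh) functions $\psi\not\equiv-\infty$ with $\vartheta+dd^c\psi\ge0$. The Lelong number of $\psi$ at $x$ is $\nu(\psi,x)$.

\subsubsection*{Logarithmic poles}

\begin{defi}
A quasi-psh function $\rho$ has \emph{logarithmic poles} if it is smooth outside a proper analytic subset $Z(\rho)$, possibly empty, and if $\rho\le c\log d_{Z(\rho)}+C$ for some $c,C>0$.
\end{defi}

This class is stable under positive linear combinations. It contains the functions with \emph{analytic singularities}, by which we mean those that are locally of the form $c\log\sum|f_i|^2+O(1)$, with $f_i$ holomorphic, and are smooth off their poles. Every proper analytic subset is the polar set of such a function \cite[Lemma 2.1]{DP04}. We use Demailly's approximation \cite[Proposition 3.7]{Dem92} in the following form.

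\begin{theorem}\label{thm:dem}
Let $\psi\in\PSH(X,\vartheta)$, $\e>0$ and $q\ge1$. There is $\rho\in\PSH(X,\vartheta+\e\omega)$ with analytic singularities such that $Z(\rho)\subset\{\nu(\psi,\cdot)>0\}$ and $e^{\rho-\psi}\in L^q$.
\end{theorem}

Indeed, the $m$-th approximant is locally $m^{-1}\log\sum|f_i|^2+O(1)$, where the $f_i$ generate the ideal of germs $f$ such that $|f|^2e^{-m\psi}$ is integrable. By Skoda's theorem this ideal is trivial where $\nu(\psi,\cdot)=0$.

\begin{defi}
A $(1,1)$-form $\vartheta$ is \emph{big} if $\vartheta+dd^c\psi\ge\e\omega$ for some quasi-psh $\psi$ and some $\e>0$. Its \emph{ample locus} $\Amp(\vartheta)$ is the set of points $x$ for which one can moreover require $\nu(\psi,x)=0$.
\end{defi}

By Theorem \ref{thm:dem}, $\psi$ can then be taken with analytic singularities and finite at $x$. Hence $\Amp(\vartheta)$ is Zariski open. For closed forms these are the usual notions \cite{Bou04,BEGZ10}.

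\subsubsection*{Two results on Hermitian metrics}

The first is due to Yau and Ko{\l}odziej \cite{Yau78,Kol98} in the K\"ahler case. In general the smooth solution is provided by \cite{TW10} and the uniform bounds by \cite{KN15,GL23}.

\begin{theorem}\label{thm:kol}
Fix $p>1$ and $A>0$. There is $C>0$ such that, for each smooth $f\ge1$ with $\|f\|_{L^p}\le A$, one can find a smooth function $w$ with
\[
\omega+dd^cw>0,\qquad -C\le w\le0,\qquad(\omega+dd^cw)^n\ge C^{-1}f\,dV .
\]
\end{theorem}

The second is the long time existence of the twisted Chern-Ricci flow; see \cite{Gil11}, the proof of \cite[Theorem 1.2]{TW15}, and \cite{To18}.

\begin{theorem}\label{thm:CRF}
Let $(\hat\omega_t)_{0\le t\le S}$ be an affine path of Hermitian metrics such that $\partial_t\hat\omega_t$ is closed, and let $\mu$ be a smooth volume form. There is a smooth function $\psi$ on $[0,S]\times X$ with $\psi_0=0$, $\hat\omega_t+dd^c\psi_t>0$ and $(\hat\omega_t+dd^c\psi_t)^n=e^{\dot\psi_t}\mu$.
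\end{theorem}

\subsection{Barriers}

We now fix a big form $\theta$, a closed form $\chi$ and $\f_0\in\PSH(X,\theta)$, and we set $\theta_t=\theta+t\chi$.

\begin{defi}\label{def:barrier}
A quasi-psh function $\rho$ is a \emph{barrier at time $s>0$} if, for some $\e>0$ and $p>1$,
\[
\theta_s+dd^c\rho\ge\e\omega\qquad\text{and}\qquad e^{(\rho-\f_0)/s}\in L^p .
\]
We let $T$ be the supremum of the times at which a barrier exists, with $T=0$ if there is none. For $0<s<T$, we let $\Omega_s$ be the set of $x\in\Amp(\theta)$ such that $\nu(\rho,x)=0$ for some barrier $\rho$ at time $s$.
\end{defi}

The integrability condition reflects the linear decay of divisorial singularities found in \cite{DGL26a}. It has to be combined with a global positivity condition, since the decay is not determined by local invariants alone (see \cite{DGL26b,Qin26}).

\begin{lem}\label{lem:barrier}
For $0<s<T$ the set $\Omega_s$ is non-empty and Zariski open, and $\Omega=\{(s,x):x\in\Omega_s\}$ is open in $(0,T)\times X$. If $x\in\Omega_s$ and $W$ is an analytic subset not containing $x$, there is a barrier $\rho$ at time $s$, with logarithmic poles, such that $x\notin Z(\rho)\supset W$.
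\end{lem}

\begin{proof}
Let $\psi$ be a barrier at time $s$. It is also a barrier at all nearby times. For $0<t<s$ the function $(1-t/s)\f_0+(t/s)\psi$ is a barrier at time $t$. Thus barriers exist at all times in $(0,T)$. Their Lelong numbers vanish almost everywhere, so $\Omega_s\ne\emptyset$.

Assume that $\nu(\psi,x)=0$. Apply Theorem \ref{thm:dem} with $q$ large. By H\"older's inequality we obtain a barrier at time $s$ which has logarithmic poles and is finite at $x$. Adding a small multiple of a function with logarithmic poles along $W$ gives the last assertion. The openness statements follow from it.
\end{proof}

\begin{exa}\label{exa:barrier}
Assume that $\chi=0$, and let $\theta+dd^c\rho_0\ge\e\omega$. Given $s>0$, Skoda's theorem shows that $(1-\eta)\f_0+\eta\rho_0$ is a barrier at time $s$ for small $\eta>0$. Hence $T=+\infty$ and $\Omega_s\supset\Amp(\theta)\cap\{\nu(\f_0,\cdot)=0\}$.

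If instead $\theta>0$ and $\f_0$ is bounded, the integrability condition is automatic. Then $T=\sup\{t:\theta_t\text{ is big}\}$ and $\Omega_s=\Amp(\theta_s)$.
\end{exa}

\subsection{Comparison principle}

We use subsolutions in the viscosity sense, and we allow an exceptional analytic set.

\begin{defi}\label{def:sub}
An upper semicontinuous function $v:[0,S)\times X\to[-\infty,+\infty)$ is a \emph{subsolution} of \eqref{eq:flow} if
\begin{itemize}
\item $v_0\le\f_0$, and $v_t\in\PSH(X,\theta_t)\cup\{-\infty\}$ for all $t$;
\item for each $S'<S$ there is a proper analytic subset $W$ with the following property: if $q$ is smooth and $v-q$ has a finite local maximum at a point of $(0,S')\times(X\setminus W)$, then at this point
\[
\theta_t+dd^cq\ge0\qquad\text{and}\qquad(\theta_t+dd^cq)^n\ge e^{\dot q}dV.
\]
\end{itemize}
\end{defi}

\begin{lem}\label{lem:comp}
Let $v$ be a subsolution on $[0,S)$ and let $\gamma$ be a Hermitian metric. Let $\phi$ be smooth on $[0,S)\times X$, with $\phi_0\ge\f_0$ and
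\[
\theta_t+\gamma+dd^c\phi_t>0,\qquad(\theta_t+\gamma+dd^c\phi_t)^n\le e^{\dot\phi_t}dV .
\]
Then $v\le\phi$.
\end{lem}

\begin{proof}
Fix $S'<S$ and $W$ as in the definition. Choose $\sigma\le0$ with logarithmic poles such that $Z(\sigma)=W$ and $dd^c\sigma\ge-\gamma$. For $0<\eta<1$ set $q=\phi-\eta\sigma+\eta/(S'-t)$. If $v-q$ is positive somewhere in $[0,S')\times X$, it reaches its maximum at a point with $t>0$ and $x\notin W$. At this point $0\le\theta_t+dd^cq\le\theta_t+\gamma+dd^c\phi$, hence
\[
e^{\dot\phi+\eta(S'-t)^{-2}}dV\le(\theta_t+dd^cq)^n\le e^{\dot\phi}dV,
\]
which is absurd. Letting $\eta\to0$ gives $v_t\le\phi_t$ outside $W$. The inequality extends to $X$ because $v_t$ is quasi-psh or identically $-\infty$.
\end{proof}

\subsection{Construction}\label{sec:constr}

Fix $(s,x_0)\in\Omega$. By Lemma \ref{lem:barrier} we can choose functions $\rho_0$ and $\rho\le-1$ with logarithmic poles, and constants $\e>0$, $p>1$ and $0<\delta<\min(s,1)/3$, such that $x_0\notin Z:=Z(\rho)\supset Z(\rho_0)$ and
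\begin{equation}\label{eq:data}
\theta+dd^c\rho_0\ge\e\omega,\qquad
\theta_t+dd^c\rho\ge\e\omega\ \text{ for }|t-s|\le3\delta,\qquad
e^{\frac{\rho-\f_0}{s-3\delta}}\in L^p .
\end{equation}
We set $S=s+3\delta$ and $I=[s-2\delta,s+2\delta]$.

\subsubsection*{Adding positivity on a tube}

By mollifying characteristic functions of tubes around $Z$, we obtain smooth functions $0\le\beta_j\le1$, $j\ge1$, such that
\begin{equation}\label{eq:cutoff}
\beta_j=1\text{ on }\{d_Z\le4^{-j}\},\qquad
\beta_j=0\text{ on }\{d_Z\ge2\cdot4^{-j}\},\qquad
|\nabla\beta_j|+|\nabla^2\beta_j|\le Cd_Z^{-2},
\end{equation}
with $C$ independent of $j$. Fix $B>0$ such that $\theta_t+B\omega>0$ for $0\le t\le S$, and set
\[
\gamma_j=(2^{-j}+B\beta_j)\,\omega .
\]
These Hermitian metrics decrease with $j$. On a given compact subset of $X\setminus Z$ they equal $2^{-j}\omega$ for $j$ large.

\begin{lem}\label{lem:positive}
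For each $j$ and for $t\in\{0,S\}$, there is a smooth function $\tilde\rho_t$ on $X$ such that $\theta_t+B\beta_j\omega+dd^c\tilde\rho_t>0$.
\end{lem}

\begin{proof}
We treat $t=S$; for $t=0$ replace $\rho$ by $\rho_0$. Let $m$ be a smooth convex function with $m(y)=0$ for $y\le-1$ and $m(y)=y$ for $y\ge1$. Take $N$ so large that $\beta_j=1$ on $\{\rho\le1-N\}$, and set $\tilde\rho_S=m(\rho+N)$. This function is smooth on $X$. Where $\rho>1-N$, positivity follows from \eqref{eq:data}. Elsewhere our form dominates
\[
m'\,(\theta_S+B\omega+dd^c\rho)+(1-m')(\theta_S+B\omega),
\]
which is positive since $0\le m'\le1$.
\end{proof}

\subsubsection*{The approximating flows}

Apply \cite[Theorem 1]{BK07} to the Hermitian metric $\theta+B\beta_j\omega+dd^c\tilde\rho_0$ and to the function $\f_0-\tilde\rho_0$. It shows that, for each $j$, the function $\f_0$ is a decreasing limit of smooth $(\theta+B\beta_j\omega)$-psh functions. By compactness these eventually lie below any given continuous function $h>\f_0$. We can therefore choose inductively smooth functions $\f_{0,j}>\f_0$, decreasing to $\f_0$, such that $\theta+\gamma_j+dd^c\f_{0,j}>0$.

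Set $\hat\rho_t=(1-t/S)\f_{0,j}+(t/S)\tilde\rho_S$. The forms $\hat\omega_t=\theta_t+\gamma_j+dd^c\hat\rho_t$ are positive for $0\le t\le S$. Theorem \ref{thm:CRF}, applied with $\mu=e^{\partial_t\hat\rho}dV$, provides a smooth function $\phi^j=\hat\rho+\psi$ on $[0,S]\times X$ such that
\begin{equation}\label{eq:approx}
\theta_t+\gamma_j+dd^c\phi^j_t>0,\qquad
(\theta_t+\gamma_j+dd^c\phi^j_t)^n=e^{\dot\phi^j_t}dV,\qquad
\phi^j_0=\f_{0,j}.
\end{equation}
Since $\gamma_j$ and $\f_{0,j}$ decrease, so does $\phi^j$, by the classical maximum principle.

\begin{prop}\label{pro:max}
The function $\f=\lim_j\phi^j$ is the largest subsolution of \eqref{eq:flow} on $[0,S)$, and on any shorter interval $[0,S')$.
\end{prop}

\begin{proof}
Lemma \ref{lem:comp} shows that $\f$ dominates every subsolution. It is upper semicontinuous and equals $\f_0$ at time $0$.

If $\f_t\not\equiv-\infty$, the current $\theta_t+(B+1)\omega+dd^c\f_t$ is positive on $X$, and it dominates $(B+1)\omega$ on $X\setminus Z$. As $Z$ has Lebesgue measure zero, it does so on $X$. Thus $\f_t\in\PSH(X,\theta_t)$.

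Assume that $\f-q$ has a finite local maximum at a point of $(0,S)\times(X\setminus Z)$. Adding a fourth order term to $q$, we can assume that the maximum is strict. Since the convergence is decreasing, $\phi^j-q$ has local maxima converging to this point. There $\theta_t+\gamma_j+dd^cq>0$ and $(\theta_t+\gamma_j+dd^cq)^n\ge e^{\dot q}dV$. We conclude by letting $j\to+\infty$.
\end{proof}

In particular $\f$ does not depend on the choices made above. Since $s$ can be taken arbitrarily close to $T$, we obtain a largest subsolution $\f$ on $[0,T)$. We call it the \emph{maximal flow}.

\section{Uniform estimates} \label{sec:unif}

\subsection{Quasi-concavity in time}

The next statement is proved in \cite{DGL26a} for a fixed closed form. We repeat the short argument, to make clear that it only needs the reference form to be affine in time.

\begin{prop}\label{pro:concave}
Let $\vartheta_t=\vartheta+t\chi$ be an affine path of $(1,1)$-forms and let $\mu$ be a smooth volume form. Let $\phi$ be smooth on $[0,S]\times X$, with $g'=\vartheta_t+dd^c\phi_t>0$ and $(g')^n=e^{\dot\phi_t}\mu$. Then $t\mapsto\phi_t-n(t\log t-t)$ is concave.
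\end{prop}

\begin{proof}
Write $\Delta'=\tr_{g'}dd^c$. We have $\ddot\phi=\tr_{g'}\partial_tg'$ and $\partial_t^2g'=dd^c\ddot\phi$. Differentiating again and using the Cauchy-Schwarz inequality, we get
\[
(\partial_t-\Delta')\ddot\phi=-|\partial_tg'|^2_{g'}\le-\ddot\phi^2/n .
\]
At a positive maximum of $t\ddot\phi$ this gives $0\le\ddot\phi-t\ddot\phi^2/n$. Hence $\ddot\phi\le n/t$ everywhere.
\end{proof}

\subsection{Zero order estimates}

We return to the setting of Section \ref{sec:constr}. The subsolution used below is modelled on one from \cite{GZ17,DGL26a}.

\begin{prop}\label{pro:c0}
There is $C>0$, independent of $j$, such that
\[
\rho-C\le\phi^j_t\le C\qquad\text{for all }t\in I .
\]
Moreover $\f_t\not\equiv-\infty$ for $t<T$, and $\f_t\to\f_0$ almost everywhere and in $L^1$ as $t\to0$.
\end{prop}

\begin{proof}
The upper bound follows from $\phi^j\le\phi^1$. The function $e^{(\rho-\f_{0,j})/(s-3\delta)}$ is continuous, so we can choose a smooth $f_j$ with
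\[
1+e^{\frac{\rho-\f_{0,j}}{s-3\delta}}\le f_j\le2+e^{\frac{\rho-\f_{0,j}}{s-3\delta}} .
\]
By \eqref{eq:data} the $f_j$ are bounded in $L^p$. Let $w_j$ be given by Theorem \ref{thm:kol}. Fix $r\in I$ and consider, for $0\le t\le r$,
\[
v_t=\Big(1-\frac tr\Big)\f_{0,j}+\frac tr(\rho+\e w_j)+n(t\log t-t)-C_1t,
\]
with $v_0=\f_{0,j}$. On $(0,r]\times(X\setminus Z)$ we have
\[
\theta_t+\gamma_j+dd^cv_t\ge\frac{\e t}r(\omega+dd^cw_j)
\qquad\text{and}\qquad
e^{\dot v_t}\le t^ne^{-C_1}e^{(\rho-\f_{0,j})/r}\le t^ne^{-C_1}f_j .
\]
For $C_1$ large, independent of $j$ and $r$, it follows that $(\theta_t+\gamma_j+dd^cv_t)^n>e^{\dot v_t}dV$.

The function $v-\phi^j$ is upper semicontinuous on $[0,r]\times X$. It vanishes at $t=0$ and equals $-\infty$ on $(0,r]\times Z$. The strict inequality above excludes a maximum in $(0,r]\times(X\setminus Z)$. Thus $v\le\phi^j$, and at time $r$ this reads $\phi^j_r\ge\rho-C$.

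Combining this bound at time $s$ with Proposition \ref{pro:concave} and letting $j\to+\infty$, we obtain
\[
\f_t\ge\Big(1-\frac ts\Big)\f_0+\frac ts(\rho-C')+n(t\log t-t),\qquad0<t\le s .
\]
Hence $\f_t\not\equiv-\infty$. As $\f$ is upper semicontinuous, we also get $\f_t\to\f_0$ pointwise on $X\setminus Z$. Convergence in $L^1$ follows by dominated convergence.
\end{proof}

\section{Higher order estimates} \label{sec:high}

We first work with an arbitrary smooth flow, in order to keep track of the constants. Let $s,\delta,S,I$ be as above, and let $\rho\le-1$ have logarithmic poles along $Z$. Let $\vartheta_t=\vartheta+t\chi$ and $F$ be smooth on $X$, and let $\phi$ be a smooth solution on $[0,S]\times X$ of
\begin{equation}\label{eq:general}
g':=\vartheta_t+dd^c\phi_t>0,\qquad(g')^n=e^{\dot\phi_t+F}\omega^n .
\end{equation}
We assume that, for some $K\ge1$ and all $t\in I$:
\begin{enumerate}
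\item[(a)] $\vartheta_t+dd^c\rho\ge K^{-1}\omega$ and $|\vartheta_t|+|\chi|\le K$;
\item[(b)] $\rho-K\le\phi_t\le K$;
\item[(c)] $|F|\le-K\rho$, and the first and second space derivatives of $\vartheta_t$ and of $F$ are bounded by $b:=e^{-K\rho}$.
\end{enumerate}
In the next two subsections, constants denoted by $C$ depend only on $X,\omega,s,\delta$ and $K$.

\subsection{Time derivative}

\begin{lem}\label{lem:dot}
For $|t-s|\le\delta$ one has $|\dot\phi_t|\le-C\rho$.
\end{lem}

\begin{proof}
By Proposition \ref{pro:concave}, the function $t\mapsto\phi_t(x)-n(t\log t-t)$ is concave. By (b), its oscillation on $I$ is at most $C-\rho(x)$. Its derivative on $[s-\delta,s+\delta]$ is therefore bounded in absolute value by $(C-\rho(x))/\delta$.
\end{proof}

\subsection{\texorpdfstring{${\mathcal C}^2$}{C2}-estimate}

\begin{theorem}\label{thm:c2}
For $|t-s|\le\delta/2$ one has, on $X\setminus Z$,
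\[
e^{C\rho}\omega\le\vartheta_t+dd^c\phi_t\le e^{-C\rho}\omega .
\]
\end{theorem}

We denote by $\la_1\ge\dots\ge\la_n$ the eigenvalues of $g'$ with respect to $\omega$, and we set
\[
\Lambda=\tr_{g'}\omega=\sum_k\la_k^{-1},\qquad\Box=\partial_t-\tr_{g'}dd^c .
\]
Fix a point of $I\times(X\setminus Z)$. Take a chart from a fixed finite atlas and make a linear change of coordinates so that, at this point, the matrix $(g_{k\bar l})$ of $\omega$ is the identity and $g'=\operatorname{diag}(\la_1,\dots,\la_n)$. The linear map and its inverse are uniformly bounded. The locally defined smooth function
\[
L=\log(g'_{1\bar1}/g_{1\bar1})
\]
satisfies $L\le\log\la_1$, with equality at the chosen point. The following lemma measures the cost of the non-closedness of $\vartheta_t$.

\begin{lem}\label{lem:AY}
At the chosen point,
\[
\Box L\le C\Lambda+\frac{Cb}{\la_1}\Big(1+\Lambda+\sum_k\frac{|\partial_kL|}{\la_k}\Big).
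\]
\end{lem}

\begin{proof}
Applying $\partial_1\partial_{\bar1}$ to $\log\det g'=\dot\phi+F+\log\det g$ gives
\[
\partial_tg'_{1\bar1}=\sum_k\frac{\partial_1\partial_{\bar1}g'_{k\bar k}}{\la_k}
-\sum_{k,l}\frac{|\partial_1g'_{k\bar l}|^2}{\la_k\la_l}+O(b).
\]
The derivatives of $\phi$ cancel in the two differences below, so (c) yields
\[
\partial_1\partial_{\bar1}g'_{k\bar k}-\partial_k\partial_{\bar k}g'_{1\bar1}=O(b),
\qquad
\partial_1g'_{k\bar1}-\partial_kg'_{1\bar1}=O(b).
\]
Keeping only the terms with $l=1$ in the double sum, we obtain
\[
\Box\log g'_{1\bar1}\le\frac{Cb}{\la_1}(1+\Lambda)
+\sum_k\frac{|\partial_kg'_{1\bar1}|^2-|\partial_1g'_{k\bar1}|^2}{\la_k\la_1^2}.
\]
Since $|y|^2-|y+z|^2\le2|y||z|$, the last sum is at most
\[
\frac{Cb}{\la_1}\sum_k\frac{|\partial_k\log g'_{1\bar1}|}{\la_k}.
\]
Finally $\log g_{1\bar1}$ does not depend on time and has bounded derivatives. Subtracting it produces the terms $C\Lambda$ and $Cb\Lambda/\la_1$.
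\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:c2}]
We use a weight slightly more singular than $\rho$. Set $\kappa=1/(2K^2)$ and
\[
h=\phi-(1+\kappa)\rho+K+1 .
\]
By (b) we have $1-\kappa\rho\le h\le-C\rho$. Together with (c) and Lemma \ref{lem:dot}, this gives
\begin{equation}\label{eq:h1}
|\dot\phi|+|F|+\log b\le Ch\qquad\text{for }|t-s|\le\delta .
\end{equation}
By (a),
\[
\vartheta_t+(1+\kappa)dd^c\rho=(1+\kappa)(\vartheta_t+dd^c\rho)-\kappa\vartheta_t\ge\frac{\omega}{2K},
\]
and therefore
\begin{equation}\label{eq:h2}
\Box h\ge\dot\phi-n+\frac{\Lambda}{2K}\ge\frac{\Lambda}{2K}-Ch .
\end{equation}
Since $\la_1\cdots\la_n=e^{\dot\phi+F}$ and $\la_k^{-1}\le\Lambda$, we also have
\begin{equation}\label{eq:h3}
\log\la_1\le Ch+(n-1)\log\Lambda .
\end{equation}

Let $\tau=t-s+\delta$, and consider on $[s-\delta,s+\delta]\times(X\setminus Z)$ the function
\[
H=\tau\log\la_1-Ah-\log h .
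\]
Here $0\le\tau\le1$. The constant $A\ge1$ will be chosen later, and the constants $C$ do not depend on it until then. As $\phi$ is smooth on $X$, the function $H$ tends to $-\infty$ along $Z$, so it reaches its maximum. If this happens at $\tau=0$, then $H\le0$. Assume that it happens at a point with $\tau>0$. We claim that, for $A$ large enough, at this point
\begin{equation}\label{eq:claim}
\log\la_1\le\log(A+1)+Ch .
\end{equation}

If $\la_1\le(A+1)bh$, this follows from \eqref{eq:h1}. Assume then that $\la_1>(A+1)bh$. The smooth function $\tau L-Ah-\log h$ has a local maximum at the same point. Hence $\tau\,\partial_kL=(A+h^{-1})\partial_kh$ and
\begin{equation}\label{eq:maxpt}
0\le\log\la_1+\tau\,\Box L-(A+h^{-1})\Box h-\frac{|\partial h|^2_{g'}}{h^2}.
\end{equation}
The gradient term of Lemma \ref{lem:AY} is controlled by the Cauchy-Schwarz inequality:
\[
\frac{Cb\,\tau}{\la_1}\sum_k\frac{|\partial_kL|}{\la_k}
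\le\frac{C(A+1)b}{\la_1}\,|\partial h|_{g'}\sqrt\Lambda
\le C\,\frac{|\partial h|_{g'}}h\sqrt\Lambda
\le\frac{|\partial h|^2_{g'}}{h^2}+C^2\Lambda .
\]
Since $b\le\la_1$, we infer that $\tau\,\Box L\le C(1+\Lambda)+h^{-2}|\partial h|^2_{g'}$. Inserting this bound, \eqref{eq:h2} and \eqref{eq:h3} in \eqref{eq:maxpt} gives
\[
\frac A{2K}\Lambda\le C\Lambda+C(A+1)h .
\]
For $A\ge4KC$ we get $\Lambda\le8KCh$. Then \eqref{eq:h3} yields \eqref{eq:claim}.

We now fix $A$, larger also than the constant $C$ in \eqref{eq:claim}. Then $H\le\log(A+1)$ at the maximum point, hence everywhere. For $\tau\ge\delta/2$ this gives $\log\la_1\le Ch\le-C'\rho$. The lower bound follows, because $\la_n\ge e^{\dot\phi+F}\la_1^{1-n}$.
\end{proof}

\subsection{Smoothness of the maximal flow}

\begin{proof}[Proof of the Smoothing Theorem]
In view of Example \ref{exa:barrier} and Propositions \ref{pro:max} and \ref{pro:c0}, it remains to prove that $\f$ is a smooth solution near a given point $(s,x_0)\in\Omega$.

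Write $dV=e^F\omega^n$. The flows $\phi^j$ of Section \ref{sec:constr} solve \eqref{eq:general} with $\vartheta_t=\theta_t+\gamma_j$. They satisfy (a), (b) and (c) with $K$ independent of $j$. Indeed, (a) follows from \eqref{eq:data} and $0\le\gamma_j\le(B+1)\omega$, and (b) is Proposition \ref{pro:c0}. Property (c) follows from \eqref{eq:cutoff}, since $\rho\le c\log d_Z+C$ and $\rho\le-1$.

By Lemma \ref{lem:dot} and Theorem \ref{thm:c2}, on a neighbourhood of $(s,x_0)$ the functions $\phi^j$ and $\dot\phi^j$ are uniformly bounded and the metrics $g'$ are uniformly equivalent to $\omega$. On this neighbourhood $\gamma_j=2^{-j}\omega$ for $j$ large, so the coefficients of \eqref{eq:approx} are bounded in every ${\mathcal C}^k$-norm.

The rest is local. Since $\Box\dot\phi^j=\tr_{g'}\chi$, the Krylov-Safonov estimate bounds $\dot\phi^j$ in a H\"older norm. The interior Evans-Krylov estimate of \cite{TWWY15}, applied at each time, then bounds $\phi^j_t$ in ${\mathcal C}^{2,\alpha}$. By interpolation $dd^c\phi^j$ is also uniformly H\"older continuous in time, and the parabolic Schauder estimates give bounds of all orders. Thus $\phi^j\to\f$ smoothly near $(s,x_0)$, and $\f$ solves \eqref{eq:flow} there with $\omega_t>0$.
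\end{proof}

\begin{remark}\label{rem:unif}
The estimate of Theorem \ref{thm:c2} passes to the limit, and the bounds are uniform in the following sense. Suppose that the maximal flow satisfies $\rho-K\le\f\le K$ on $I\times X$. Since $\phi^j$ decreases to $\f$, we have $\rho-K\le\phi^j\le K+1$ there for $j$ large. Hence the ${\mathcal C}^k$-norms of $\f$ near $(s,x_0)$ are controlled by $K,s,\delta,\e,\rho$, by the bounds (c) for $F$, by the ${\mathcal C}^2(X)$-norms of $\theta$ and $\chi$, and by the derivatives of $\theta,\chi,F$ near $x_0$.
\end{remark}

\section{Stationary solutions and applications} \label{sec:ell}

\subsection{Proof of the Main Theorem}

Here $X$ is K\"ahler and $\theta$ is closed and big. We use the following facts from \cite{BEGZ10}, where $V_\theta$ denotes the largest non-positive $\theta$-psh function.
\begin{itemize}
\item Every $\psi\in\PSH(X,\theta)$ satisfies $\int_X\langle(\theta+dd^c\psi)^n\rangle\le\vol(\theta)$.
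\item If $0\le f\in L^p$, $p>1$, and $\int_Xf\,dV=\vol(\theta)$, there is a unique $u\in\PSH(X,\theta)$ with $\sup_Xu=0$ and $\langle(\theta+dd^cu)^n\rangle=f\,dV$. It has minimal singularities: $u\ge V_\theta-C$, where $C$ depends on $f$ only through an upper bound for $\|f\|_{L^p}$.
\end{itemize}

\begin{proof}[Proof of the Main Theorem]
The density $e^{\la u}$ lies in $L^p$ for some $p>1$. This is clear for $\la\ge0$, and for $\la<0$ it follows from the openness theorem \cite{Ber15}. Hence $u$ has minimal singularities. In particular it is locally bounded on $\Amp(\theta)$.

Let $\f$ be the maximal flow with $\chi=\la\theta$ and $\f_0=u$. We only consider times with $1+\la t>0$. Let $\theta+dd^c\rho_0$ be a K\"ahler current with analytic singularities. Then $\rho_0\le u+C$, so
\[
\frac{(1+\la t)\rho_0-u}t\le\la u+C_t .
\]
Thus $(1+\la t)\rho_0$ is a barrier at time $t$, and $\Omega_t=\Amp(\theta)$. Set
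\[
v_t=(1+\la t)u+n\int_0^t\log(1+\la r)\,dr .
\]
We claim that $\f=v$. Both assertions of the theorem then follow from the Smoothing Theorem and from Theorem \ref{thm:c2}, applied with $\rho=(1+\la s)\rho_0-1$.

\smallskip

We first check that $v$ is a subsolution, with $W=X\setminus\Amp(\theta)$. Assume that $v-q$ has a local maximum at $(t,x)$, where $t>0$ and $x\in\Amp(\theta)$. Then $\dot q=\la u(x)+n\log(1+\la t)$ at this point. Up to an additive constant, $q_1=q(t,\cdot)/(1+\la t)$ touches $u$ from above at $x$. Bounded pluripotential subsolutions are viscosity subsolutions \cite[Section 1]{EGZ11}, so at $x$
\[
\theta+dd^cq_1\ge0\qquad\text{and}\qquad(\theta+dd^cq_1)^n\ge e^{\la u(x)}dV .
\]
(When $\la<0$, apply the cited result to the continuous density $e^{\la q_1}\le e^{\la u}$.) These are the required inequalities. By maximality, $w:=\f-v\ge0$ on $\Amp(\theta)$.

\smallskip

The reverse inequality comes from the total mass. Set $\mu=e^{\la u}dV$. For $x\in\Amp(\theta)$ the function $t\mapsto w_t(x)$ is smooth for $t>0$, and
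\[
e^{\dot w_t}\mu=(1+\la t)^{-n}(\theta_t+dd^c\f_t)^n\qquad\text{on }\Amp(\theta).
\]
Since $\vol(\theta_t)=(1+\la t)^n\vol(\theta)$, we infer that $\int e^{\dot w_t}d\mu\le\vol(\theta)=\mu(X)$. By Proposition \ref{pro:c0}, $w_t\to0$ almost everywhere as $t\to0$. The inequality $\dot w\le e^{\dot w}-1$ and Tonelli's theorem now give
\[
0\le\int w_t\,d\mu\le\int_0^t\int(e^{\dot w_r}-1)\,d\mu\,dr\le0 .
\]
Thus the quasi-psh functions $\f_t$ and $v_t$ agree almost everywhere, hence everywhere.
\end{proof}

\subsection{Singular densities}

On a resolution of a log terminal pair one meets densities of the form $\prod|s_i|^{2a_i}$ with $a_i>-1$. They are covered by the next statement.

\begin{theorem}\label{thm:sing}
Let $X$ and $\theta$ be as in the Main Theorem. Let $G$ be smooth outside a proper analytic subset $W$, with
\[
|G|\le C(1-\log d_W),\qquad|\nabla G|+|\nabla^2G|\le Cd_W^{-C},\qquad e^G\in L^p\ \text{ for some }p>1,
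\]
and $\int_Xe^GdV=\vol(\theta)$. Then the solution $u$ of $\langle(\theta+dd^cu)^n\rangle=e^GdV$, $\sup_Xu=0$, is smooth on $\Amp(\theta)\setminus W$.
\end{theorem}

\begin{proof}
Let $\beta'_k$ be cut-off functions as in \eqref{eq:cutoff} for the set $W$. Put $G_k=(1-\beta_k')G+c_k$, where $c_k$ is chosen so that $\int_Xe^{G_k}dV=\vol(\theta)$. Since $e^{G_k-c_k}\le1+e^G$, we have $c_k\to0$ and the $e^{G_k}$ are bounded in $L^p$. The corresponding normalized solutions $u_k$ thus satisfy $V_\theta-C\le u_k\le0$.

Fix $x_0\in\Amp(\theta)\setminus W$. Choose $\rho\le-1$ with logarithmic poles such that $\theta+dd^c\rho\ge\e\omega$ and $x_0\notin Z(\rho)\supset W$. Then $\rho-C\le u_k\le0$, and the volume forms $e^{G_k}dV$ satisfy (c) uniformly in $k$. By the previous proof, $u_k$ is the maximal flow starting from itself, for $\chi=0$ and the volume form $e^{G_k}dV$. Remark \ref{rem:unif} shows that the $u_k$ are bounded in ${\mathcal C}^\infty_{\rm loc}(X\setminus Z(\rho))$.

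A subsequence converges in $L^1(X)$, and smoothly outside $Z(\rho)$, to a normalized $\theta$-psh function with non-pluripolar measure $e^GdV$. By uniqueness this function is $u$.
\end{proof}

\subsection{The flow past its singular times}

Let $\omega_0$ be a Hermitian metric on a compact complex manifold $X$. Take $\theta=\omega_0$, $\chi=-\Ric(dV)$ and $\f_0=0$. Then \eqref{eq:flow} is the Chern-Ricci flow $\partial_t\omega_t=-\Ric(\omega_t)$, which is the K\"ahler-Ricci flow when $\omega_0$ is K\"ahler.

\begin{theorem}\label{thm:KRF}
The maximal flow $\omega_t$ exists as long as $\omega_0+t\chi$ is big, and it is smooth on $\Amp(\omega_0+t\chi)$. It coincides with the classical flow up to the first singular time of the latter.

If $X$ is K\"ahler and $K_X$ is big, then $T=+\infty$ and $\omega_t/t$ converges in ${\mathcal C}^\infty_{\rm loc}(\Amp(\chi))$ to the singular K\"ahler-Einstein metric of $X$ as $t\to+\infty$.
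\end{theorem}

\begin{proof}
The first sentence is part of the Smoothing Theorem. The potential $\phi$ of the classical flow is a subsolution, so $\phi\le\f$. On a compact interval of its existence, $\phi+C\eta t$ satisfies the assumptions of Lemma \ref{lem:comp} with $\gamma=\eta\omega$, for some $C$ independent of $\eta>0$. Hence $\f\le\phi$.

Assume now that $X$ is K\"ahler and that $\chi$ is big. Then $\omega_0+t\chi$ is big for all $t$. The K\"ahler-Einstein metric is $\chi+dd^cu$, where $u$ solves \eqref{eq:MA} for the form $\chi$ and $\la=1$. For real $k\ge1$, the function
\[
\f^k_t=k^{-1}\f_{kt}-nt\log k
\]
is the maximal flow for the path $k^{-1}\omega_0+t\chi$ with initial datum $0$. By maximality $\f^k$ decreases with $k$, and it dominates the subsolution $tu+n(t\log t-t)$. Let $\f^\infty$ be the limit. It is invariant under the same rescalings, hence
\[
\f^\infty_t=t\tilde u+n(t\log t-t)\qquad\text{with }\tilde u\in\PSH(X,\chi),\ \tilde u\ge u .
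\]

Given $x_0\in\Amp(\chi)$, choose $\rho\le-1$ with logarithmic poles, finite at $x_0$, and $\e,\delta>0$ such that $t\chi+dd^c\rho\ge\e\omega$ for $|t-1|\le3\delta$. For these times $\rho/t$ is $\chi$-psh, so $\rho\le tu+C$. Therefore $\rho-K\le\f^k_t\le\f^1_t\le K$ with $K$ independent of $k$. By Remark \ref{rem:unif}, $\f^k\to\f^\infty$ smoothly near $\{1\}\times(X\setminus Z(\rho))$.

It follows that $(\chi+dd^c\tilde u)^n=e^{\tilde u}dV$ outside $Z(\rho)$. Thus $\int_Xe^{\tilde u}dV\le\vol(\chi)=\int_Xe^udV$, which forces $\tilde u=u$. We conclude since $\omega_k/k=k^{-1}\omega_0+\chi+dd^c\f^k_1$.
\end{proof}

\end{document}
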